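# The exact lower tail and the valleys of the critical two-dimensional stochastic heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the mass that the critical two-dimensional stochastic heat flow, started from flat data, gives to a ball at a fixed time. We prove that
$$-\log\mathbb P(Z\le e^{-z})\sim\frac{3+2\sqrt2}{12}\,\frac{z^3}{\log z}\qquad(z\to\infty).$$
For the ball-to-ball mass the constant is four times smaller. The best previous estimate was the one-sided bound $\mathbb P(Z\le e^{-z})\le e^{-cz^2}$. We deduce the exact growth of the negative moments, an almost sure law for the spatial minimum, and the macroscopic multifractal spectrum of the valleys.

## 1. Introduction

The critical two-dimensional stochastic heat flow (SHF) of Caravenna, Sun and Zygouras [CSZ1] gives a meaning to the equation $\partial_tu=\frac12\Delta u+u\xi$ on $\mathbb R^2$, where $\xi$ is space-time white noise. At time $t$ it is a random measure $Z_t(dx,dy)$ whose law depends on a parameter $\theta\in\mathbb R$. We use the normalization of Tsai [T], so $\mathbb EZ_t(dx,dy)=p_t(y-x)\,dx\,dy$ with $p_t$ the standard heat kernel. Write
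$$Z_t(\varphi,\psi)=\iint\varphi(x)\psi(y)\,Z_t(dx,dy).$$

### Previous results

How unlikely is it that a ball receives very little mass? The positivity and the small values of this mass are Open Problems 2 and 5 in the survey [CSZ2, Section 11]. The following is known.

* Clark and Tsai [CT] and Nakashima [N] proved strict positivity.
* Nakashima [N] bounded the probability that the ball-to-ball mass is below $e^{-z}$ by $\exp(-cz^a)$, for every $a<2/3$.
* Liu and Xie [LX] proved that $\mathbb P(Z_t(\varphi,1)\le e^{-z})\le e^{-cz^2}$ for large $z$, and that $\mathbb EZ_t(\varphi,1)^{-q}\le e^{Cq(q+1)}$ for all $q>0$. This settled the finiteness of negative moments. Their method is a main input to the construction of the critical 2D KPZ process [B+].

To our knowledge the true order of the lower tail was unknown, and no lower bound on these probabilities had been proved.

### New results

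Call $\varphi:\mathbb R^2\to[0,\infty)$ a *bump* if it is bounded, measurable, compactly supported, and bounded away from zero on some open disc. Put
$$J=\int_0^1\frac{du}{\sqrt{1+u}}=2(\sqrt2-1),\qquad \kappa=\frac1{3J^2}=\frac{3+2\sqrt2}{12}.$$

**Theorem 1.** Fix $t>0$, $\theta\in\mathbb R$ and a bump $\varphi$. Suppose that either

* $\psi$ is bounded and measurable with $\inf\psi>0$, in which case set $m=1$; or
* $\psi$ is a bump, in which case set $m=2$.

Then
$$\lim_{z\to\infty}\frac{\log z}{z^3}\,\log\mathbb P\big(Z_t(\varphi,\psi)\le e^{-z}\big)=-\frac{\kappa}{m^2}.$$

Thus the limit depends only on the number $m$ of compactly supported ends.

**Corollary 2.** In the same setting,
$$\log\mathbb E\,Z_t(\varphi,\psi)^{-q}\sim\tfrac23(2-\sqrt2)\,m\,q^{3/2}\sqrt{\log q}\qquad(q\to\infty).$$

To describe the valleys, recall the macroscopic Hausdorff dimension of Barlow and Taylor, in the form used in [KKX]. Let $\mathcal S_n=[-e^n,e^n)^2\setminus[-e^{n-1},e^{n-1})^2$. Let $\nu^n_\rho(E)$ be the infimum of $\sum_i(\operatorname{side}(Q_i)/e^n)^\rho$ over all covers of $E\cap\mathcal S_n$ by axis-parallel squares $Q_i$ of side at least $1$. Then
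$$\operatorname{Dim}_H E=\inf\Big\{\rho>0:\sum_n\nu_\rho^n(E)<\infty\Big\}.$$

For a continuous bump $\varphi$, let $H(x)=\log Z_t(\varphi(\cdot-x),1)$. By time reversal, $H$ has the law of the logarithm of the smoothed flow started from flat data. Set
$$g(r)=(\log r\,\log\log r)^{1/3},\qquad \gamma_*=2(\sqrt2-1)^{2/3},$$
$$\mathcal V_\gamma=\{x:\ |x|\ge e^e,\ H(x)\le-\gamma\,g(|x|)\}.$$

**Theorem 3.** For each $\gamma\in(0,\gamma_*]$, almost surely
$$\operatorname{Dim}_H\mathcal V_\gamma=2-\frac{3+2\sqrt2}{4}\,\gamma^3.$$
For $\gamma>\gamma_*$ the set $\mathcal V_\gamma$ is almost surely bounded. Moreover,
$$\lim_{R\to\infty}\frac{\min_{|x|\le R}H(x)}{g(R)}=-\gamma_*\qquad\text{a.s.}$$

For comparison, the minimum in one dimension has order $-(\log R)^{2/5}$ [SM].

### Method

Khoshnevisan, Kim and Xiao [KKX] computed the multifractal spectrum of the *peaks* of function-valued stochastic heat equations. Their key idea, which builds on localization estimates of Conus, Joseph and Khoshnevisan, is to replace the solution by localized versions that are exactly independent. One-point estimates can then be multiplied, and they produce "thick" sets of exceptional points.

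Their Picard iteration is not available for the SHF, so we localize the Feynman–Kac paths instead. We do this in three ways.

1. **Tubes** give the upper bound in Theorem 1. Disjoint tubes were also used in [N], and in each tube we apply the convexity estimate of [LX]. The new ingredient is a random family of curves, any two of which typically cross quickly and at most once. This yields the sharp second moment.
2. **Small space-time boxes** give the lower bound. We tilt the noise by the independent partition functions of the boxes, with strengths given by an explicit solution of a Hamilton–Jacobi equation. Related changes of measure are used for strong disorder in [BCT].
3. **Large discs** give Theorem 3, following the thick-set argument of [KKX].

In both bounds the cost is spread over about $\log z$ time scales. Multiscale lower deviations of lattice models are studied in [CGM, BA], and the optimal-fluctuation heuristics go back to [KK].

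## 2. Preliminaries

We write $\mathbb P,\mathbb E$ for the noise and $P,E$ for paths and other auxiliary randomness. Under $P_x$, $B$ is a planar Brownian motion started at $x$.

Let $j$ be a smooth radial probability density supported in the unit disc. Put $j_\varepsilon=\varepsilon^{-2}j(\cdot/\varepsilon)$ and $\Phi_\varepsilon=j_\varepsilon*j_\varepsilon$. Then $\Phi_\varepsilon$ is a probability density, is at most $C\varepsilon^{-2}$, and vanishes for $|x|>2\varepsilon$. Let $\beta=\beta_\varepsilon(\theta)$ be the critical coupling of [T, (1.6)]. It satisfies
$$\frac1\beta=\frac1{4\pi}\log\varepsilon^{-2}+O(1).\tag{2.1}$$

For a continuous path $X$ on a time interval $I$, define
$$\zeta_X(s,x)=\sqrt\beta\,1_I(s)\,j_\varepsilon(x-X_s),\qquad \mathcal E(X)=\exp\big(\xi(\zeta_X)-\tfrac12\|\zeta_X\|_2^2\big).$$
We take a jointly measurable version. The weight $\mathcal E(X)$ depends only on the noise within spatial distance $\varepsilon$ of the graph of $X$, and
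$$\mathbb E\,\mathcal E(X)=1,\qquad\mathbb E\,\mathcal E(X)\mathcal E(X')=\exp\Big(\beta\int_I\Phi_\varepsilon(X_s-X'_s)\,ds\Big).\tag{2.2}$$
The mollified flow is given by the Feynman–Kac formula
$$Z^\varepsilon_t(\varphi,\psi)=\int\varphi(x)\,E_x\big[\mathcal E(B|_{[0,t]})\,\psi(B_t)\big]\,dx.$$
Its law is unchanged if $[0,t]$ is replaced by another interval of length $t$.

We use three results from the literature.

**(A) Convergence** [T, Proposition 1.5]. As $\varepsilon\to0$, $Z_t^\varepsilon\to Z_t$ in law in the vague topology. All these measures have mean $p_t(y-x)\,dx\,dy$. By $L^1$ approximation, finitely many variables $Z^\varepsilon_t(\varphi_i,\psi_i)$, with $\varphi_i$ integrable and $\psi_i$ bounded, therefore converge jointly in law.

**(B) Moments** ([BC], [GQT, Theorem 1.6]; see [T, Section 2.1]). For $\varphi,\psi\in L^2(\mathbb R^2)$,
$$\mathbb E\,Z_t^\varepsilon(\varphi,\psi)^n\to\langle\varphi^{\otimes n},\mathcal Q_n(t)\psi^{\otimes n}\rangle.$$
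Here $\mathcal Q_n$ is the delta-Bose semigroup on $L^2(\mathbb R^{2n})$, and $\sup_{t\le1}\|\mathcal Q_n(t)\|<\infty$. The limiting variance is
$$4\pi\iint_{0<r<s<t}K(s-r)\iint(p_r*\varphi)(x)^2\,p_{(s-r)/2}(y-x)\,(p_{t-s}*\psi)(y)^2\,dx\,dy\,dr\,ds,\tag{2.3}$$
where $K(r)=\int_0^\infty r^{u-1}e^{\theta u}\,\Gamma(u)^{-1}du$.

**(C) Gaussian convexity** [C, Theorem 1]. If $F$ is a convex Lipschitz function of a finite-dimensional standard Gaussian vector, then $\Lambda(\lambda)=\lambda^{-1}\log\mathbb Ee^{\lambda F}$, with $\Lambda(0)=\mathbb EF$, is convex on $\mathbb R$.

The next lemma is essentially due to Liu and Xie [LX]. We need it for an arbitrary law on paths.

**Lemma 4.** Let $\mu$ be a probability measure on continuous paths on a bounded interval, and let $W=\int\mathcal E\,d\mu$. If $v>0$ and $\mathbb EW^2\le e^v$, then
$$\mathbb P(W\le e^{-x})\le\exp\Big(-\frac{(x-v/2)_+^2}{2v}\Big)\qquad(x\in\mathbb R).$$

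*Proof.* Suppose first that $\mu$ has finite support. Then (C) applies to $F=\log W$. Since $\Lambda(1)=0$, convexity gives $\Lambda(-q)\ge-(q+1)\Lambda(2)$ for $q>0$. That is,
$$\mathbb EW^{-q}\le(\mathbb EW^2)^{q(q+1)/2}.$$

For general $\mu$, note that $\mathbb E\,\mathcal E(X)^2$ is a finite constant. Empirical measures of independent samples from $\mu$ therefore provide finitely supported measures for which $W_n\to W$ in $L^2(\mathbb P)$ and almost surely. Fatou's lemma extends the inequality to $W$. For $x>v/2$, apply Markov's inequality with $q=(x-v/2)/v$. ∎

**Convention.** In Sections 3 and 4, estimates hold for all large $z$ and then for all $\varepsilon<\varepsilon_0(z)$. The constants $c,C$ depend on neither $z$ nor $\varepsilon$. The terms $o(1)$ tend to zero as $z\to\infty$, uniformly in such $\varepsilon$. We fix $\eta\in(0,1/10)$ and let $\eta\to0$ at the end.

## 3. The upper bound

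The law of the noise is invariant under the shears $(s,x)\mapsto(s,x+x_0+sv)$. By Girsanov's theorem, a shear translates $\varphi$ and $\psi$ separately and multiplies them by exponential factors. We may thus assume that $\varphi\ge c$ near the origin, and that $\psi\ge c$ near the origin when $m=2$. When $m=1$ we take $v=0$, so $\psi\ge c$ everywhere.

### 3.1 A random family of paths

Run the flow on $I=[s_0,s_1]$, where $s_0=1/z$ and $s_1=s_0+t$. Let $T=2s_1$ if $m=1$, and $T=s_0+s_1$ if $m=2$. Define
$$\omega(s)=\frac{s(T-s)}T,\qquad\tau(s)=\log\frac s{T-s},\qquad L=\log(Tz-1)=\log z+O(1).$$
The variable $u=\tau/L$ ranges over $[-1,m-1]$ as $s$ ranges over $I$. We use $s,\tau,u$ as corresponding time variables, and a dot denotes $d/ds$. We have
$$d\tau=\frac{ds}\omega,\qquad|\dot\omega|\le1,\qquad\omega\le\min\{s,\ T-s,\ Te^{-|\tau|}\},\tag{3.1}$$
and $\omega\ge1/(2z)$ on $I$.

Let $Y$ be a planar Brownian bridge from $0$ to $0$ on $[0,T]$. Then $Y_s=\sqrt{\omega(s)}\,U_\tau$, where $U$ is a stationary Ornstein–Uhlenbeck process whose coordinates have covariance $e^{-|\tau_1-\tau_2|/2}$.

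Fix a closed square $A\subset\mathbb R^2$; constants may depend on it. Let $a$ be uniform on $A$ and let $b$ be uniform on the disc of radius $1/L$ about the origin, with $a,b,Y$ independent. Put $N=\sqrt{z/L}$ and $\varrho(u)=(1+|u|)^{-1/4}$. On $I$ define
$$R_\tau=N\varrho(u)(a+ub),\qquad y_s=\sqrt{\omega(s)}\,R_\tau,\qquad X=y+Y.$$
Extend $y$ linearly to $[0,s_0]$ and $[s_1,T]$, with $y_0=y_T=0$.

On $I$ we have $\dot y=\omega^{-1/2}(\partial_\tau R+\frac12\dot\omega R)$, where $|R|\le CN$ and $|\partial_\tau R|\le CN/L$. By (3.1), the two linear pieces have energy $O(N^2)$. Since $\int_{-1}^{m-1}\varrho^2\,du=mJ$, we obtain
$$\frac12\int_0^T|\dot y|^2ds\le\frac18\int_{\tau(I)}|R|^2d\tau+CN^2\le k_Az+\frac{Cz}L,\qquad k_A:=\frac{mJ}8\max_{a\in A}|a|^2.\tag{3.2}$$

Let $\delta=z^{-1+4\eta}$, and let $\mathcal G$ be the event that the following three conditions hold:

* $|U_\tau|\le L$ on $\tau(I)$;
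* $|U_{\tau_1}-U_{\tau_2}|\le L\delta^{-1/2}|\tau_1-\tau_2|$ for all $\tau_1,\tau_2\in\tau(I)$ with $|\tau_1-\tau_2|\ge\delta$;
* $\int_0^T\dot y\cdot dY\le z/L$.

Then $P(\mathcal G)\to1$. Indeed, cover $\tau(I)$ by $O(L/\delta)$ consecutive intervals of length $\delta$. On each one, except with probability $Ce^{-cL^2}$, the process $U$ starts within $L/2$ of the origin and oscillates by at most $L\sqrt\delta/3$. A union bound gives the first two conditions. Given $a,b$, the integral in the third condition is a centred Gaussian variable of variance $O(z)$.

Define the localized partition function
$$W_A=E[\mathcal E(X)\mid\mathcal G].$$

**Lemma 5.** We have $Z_t^\varepsilon(\varphi,\psi)\ge e^{-k_Az-Cz/L}\,W_A$. For a fixed finite family of disjoint closed squares, the variables $W_A$ are independent.

*Proof.* With respect to Brownian motion on $I$ started from Lebesgue measure, the law of $Y|_I$ has density
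$$p_{s_0}(Y_{s_0})\,p_{T-s_1}(Y_{s_1})/p_T(0)\le Cz^2.$$
Put $\Psi(Y)=\varphi(Y_{s_0})\,\mathcal E(Y|_I)\,\psi(Y_{s_1})$. The Cameron–Martin formula for the bridge, averaged over $a$ and $b$, gives
$$Z_t^\varepsilon(\varphi,\psi)\ge cz^{-2}E\Psi(Y)=cz^{-2}E\Big[\Psi(X)\exp\Big(-\int_0^T\dot y\cdot dY-\frac12\int_0^T|\dot y|^2ds\Big)\Big].$$
On $\mathcal G$ we have $|X_{s_0}|\le z^{-1/2}(CN+L)=o(1)$. If $m=2$, the same bound holds for $X_{s_1}$. Hence $\Psi(X)\ge c\,\mathcal E(X)$ on $\mathcal G$, and the first claim follows from (3.2).

On $\mathcal G$, the point
$$\frac{X_s}{N\varrho\sqrt\omega}=a+ub+\frac{U_\tau}{N\varrho}$$
stays within distance $o(1)$ of $A$. So for large $z$, the graphs of the paths belonging to different squares lie in disjoint deterministic compact subsets of $I\times\mathbb R^2$. For small $\varepsilon$, the variables $W_A$ then depend on disjoint parts of the noise. ∎

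### 3.2 The second moment

**Lemma 6.** We have $\mathbb EW_A^2\le1+v_A$, where
$$v_A=\frac{4\pi mJL}{(1-5\eta)\,|A|\,z}.$$

*Proof.* Mark an independent copy of the construction with primes. Put $D=X-X'$ and $V_s=\beta\Phi_\varepsilon(D_s)$. By (2.2) and the identity $e^{\int_IV}-1=\int_IV_s\exp(\int_s^{s_1}V)\,ds$,
$$\mathbb EW_A^2-1=P(\mathcal G)^{-2}\int_IE\Big[V_s\exp\Big(\int_s^{s_1}V_r\,dr\Big);\ \mathcal G\cap\mathcal G'\Big]ds.\tag{3.3}$$

*Step 1: two conditional bounds.* Let $\mathcal F_s$ be generated by $a,b,a',b'$ and the two bridges up to time $s$. For $r>s$, given $\mathcal F_s$, the vector $D_r$ is Gaussian with variance $2(r-s)(T-r)/(T-s)$ in each coordinate. Hence
$$E[\Phi_\varepsilon(D_r)\mid\mathcal F_s]\le k(s,r):=\min\Big\{\frac C{\varepsilon^2},\frac1{4\pi(r-s)}\Big\}+\frac1{4\pi(T-r)}.$$

We use a weighted form of Khasminskii's argument. Suppose that $w\ge1$ on $[s,\bar s]\subset I$, that $M<1/\beta$, and that
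$$\int_r^{\bar s}k(r,r_1)\,w(r_1)\,dr_1\le M\,w(r)\qquad\text{for all }r\in[s,\bar s].$$
Expand $\exp(\int_s^{\bar s}V)$ in time-ordered integrals and condition successively. The term of order $n$ has conditional expectation at most $(\beta M)^nw(s)$. Therefore
$$\beta\,E\Big[\exp\Big(\int_s^{\bar s}V\Big)\,\Big|\,\mathcal F_s\Big]\le\frac{w(s)}{1/\beta-M}.\tag{3.4}$$

For the first application, define $s^+$ by $\tau(s^+)=\min\{\tau(s)+\delta,\tau(s_1)\}$. By (3.1), $s^+-s\le C\delta e^{-|\tau(s)|}$ and $\int_s^{s^+}dr/(T-r)\le\delta$. So we may take $w=1$ and
$$M=\frac1{4\pi}\log\big(\delta e^{-|\tau(s)|}\varepsilon^{-2}\big)+C.$$
By (2.1) and (3.4), uniformly in $s\in I$,
$$\beta\,E\Big[\exp\Big(\int_s^{s^+}V\Big)\,\Big|\,\mathcal F_s\Big]\le\frac{4\pi}{(1-4\eta-o(1))\,L\,(1+|u|)}.\tag{3.5}$$

For the second application, take $\bar s=s_1$ and $w(r)=e^{\lambda(T-r)}(z(T-r))^\eta$, where $\lambda\geq 1$. This weight is at least $1$ on $I$. Integrating the two terms of $k$ separately, we may take
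$$M=\frac1{4\pi}\log\frac1{\lambda\varepsilon^2}+C+\frac1{4\pi\eta},$$
with $C$ independent of $\lambda$. Choose the constant $\lambda=\lambda(\eta)$ so large that $1/\beta-M\ge1$. Then
$$\beta\,E\Big[\exp\Big(\int_s^{s_1}V\Big)\,\Big|\,\mathcal F_s\Big]\le Cz^\eta.\tag{3.6}$$

*Step 2: typical pairs interact during only one short window.* Let $\mathcal B=\{|b-b'|<z^{-\eta}\}$, so that $P(\mathcal B)\le L^2z^{-2\eta}$. Consider
$$\Delta_\tau:=\frac{D_s}{\varrho\sqrt\omega}=N\big(a-a'+u(b-b')\big)+\frac{U_\tau-U'_\tau}{\varrho(u)}.$$
The function $1/\varrho$ is bounded, and is $C/L$-Lipschitz in $\tau$. Hence on $\mathcal G\cap\mathcal G'\cap\mathcal B^c$, whenever $|\tau_1-\tau_2|\ge\delta$,
$$|\Delta_{\tau_1}-\Delta_{\tau_2}|\ge|\tau_1-\tau_2|\big(z^{1/2-\eta}L^{-3/2}-CLz^{1/2-2\eta}\big)\ge\delta.$$
On the other hand, $V_s>0$ forces $|\Delta_\tau|\le C\varepsilon\sqrt z$. So on this event, for small $\varepsilon$, $V_s>0$ implies that $V_r=0$ for all $r\in(s^+,s_1]$.

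*Step 3: integration.* Split the expectation in (3.3) according to $\mathcal B$. On $\mathcal B^c$, Step 2 lets us replace $s_1$ by $s^+$. Now drop the restriction to $\mathcal G\cap\mathcal G'$ and condition on $\mathcal F_s$. Apply (3.5) on $\mathcal B^c$ and (3.6) on $\mathcal B$.

The remaining random factor is $\Phi_\varepsilon(D_s)$. Integrating over $a$ alone gives
$$E[\Phi_\varepsilon(D_s)\mid b,a',b',Y,Y']\le\frac1{|A|\,N^2\varrho^2\,\omega}.$$
Since $ds/\omega=L\,du$, we obtain
$$\mathbb EW_A^2-1\le\frac{1+o(1)}{|A|N^2}\int_{-1}^{m-1}\Big(\frac{4\pi}{(1-4\eta)L(1+|u|)}+CL^2z^{-\eta}\Big)\frac{L\,du}{\varrho(u)^2}.$$
The right side equals $(1+o(1))\,4\pi mJL/((1-4\eta)|A|z)$, which is at most $v_A$ for large $z$. ∎

### 3.3 Conclusion

Fix a finite family of disjoint closed squares. Lemmas 4, 5 and 6 give
$$\mathbb P\big(Z_t^\varepsilon(\varphi,\psi)<2e^{-z}\big)\le\prod_A\mathbb P\big(W_A\le e^{-(1-k_A-o(1))z}\big)\le\exp\Big(-\frac{(1-5\eta)z^3}{8\pi mJL}\Big[\sum_A|A|(1-k_A)_+^2-o(1)\Big]\Big).$$
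The event on the left is open, so by (A) the final bound also holds for $Z_t(\varphi,\psi)$.

By the choice of the squares, the sum can be made arbitrarily close to
$$\int_{\mathbb R^2}\Big(1-\frac{mJ|a|^2}8\Big)_+^2da=\frac{8\pi}{3mJ}.$$
Let $z\to\infty$, then refine the squares, and then let $\eta\to0$. This proves
$$\limsup_{z\to\infty}\frac{\log z}{z^3}\log\mathbb P\big(Z_t(\varphi,\psi)\le e^{-z}\big)\le-\frac1{3m^2J^2}=-\frac\kappa{m^2}.$$

## 4. The lower bound

### 4.1 One box

**Lemma 7.** Let $\delta>0$ be small, let $\ell=\log(1/\delta)$, and let $\varepsilon<\varepsilon_0(\delta)$. Let $S$ be a square of side $\ell^2\sqrt\delta$. There is a centred random variable $\chi_S$, depending only on the noise in $[0,\delta]\times S$, with the following properties. Here $o(1)$ refers to $\delta\to0$.

1. We have $|\chi_S|\le\ell^{11}$ and $\mathbb E\chi_S^2\le(1+o(1))\dfrac{\ell\,|S|}{4\pi\delta}$.
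2. For every path $X$ on $[0,\delta]$, the number $q_S(X):=\mathbb E[\chi_S\,\mathcal E(X)]$ is nonnegative. Moreover,
$$\frac1{|S|}\int_SE_x\big[q_S(B);\ B[0,\delta]\subset S\big]\,dx\ge1.$$

*Proof.* Let $S_1\subset S_2\subset S$ be the concentric squares at distances $\ell\sqrt\delta$ and $\sqrt\delta$ from $\partial S$. Put
$$W=\frac{Z^\varepsilon_\delta(1_{S_1},1_S)}{|S|},\qquad\widetilde W=\frac1{|S|}\int_{S_1}E_x\big[\mathcal E(B);\ B[0,\delta]\subset S_2\big]dx,\qquad\widehat W=\min\{\widetilde W,\ell^6\}.$$
For $\varepsilon<\sqrt\delta$, the last two variables depend only on the noise in $[0,\delta]\times S$.

By (B), $\mathbb EW^3\le C$ for small $\varepsilon$, with $C$ independent of $\delta$. We also have $0\le\widetilde W\le W$, and a Brownian exit estimate gives $\mathbb E(W-\widetilde W)\le Ce^{-c\ell^2}$. Consequently
$$\mathbb E(W-\widetilde W)^2\le\big(\mathbb E(W-\widetilde W)\;\mathbb EW^3\big)^{1/2}\le Ce^{-c\ell^2},\qquad\mathbb E(\widetilde W-\widehat W)^2\le C\ell^{-6}.\tag{4.1}$$

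Next apply (2.3) to $Z_\delta^\varepsilon(1_{S_1},1_S)$. Restrict the spatial integral to points $x\in S$ at distance at least $2\ell\sqrt\delta$ from $\partial S$, and to $|y-x|\le\ell\sqrt\delta$. This shows that it is at least $(1-o(1))|S|$, uniformly in $r,s$. The time integral is
$$\iint_{0<r<s<\delta}K(s-r)\,dr\,ds=\delta\int_0^\infty\frac{e^{-(\ell-\theta)u}}{\Gamma(u+2)}\,du=(1+o(1))\frac\delta\ell.$$
Together with (4.1), this gives
$$\sigma^2:=\operatorname{Var}\widetilde W\ge(1-o(1))\frac{4\pi\delta}{\ell|S|}=(4\pi-o(1))\,\ell^{-5}.$$
By (4.1) again, $\|\widetilde W-\widehat W\|_2=o(\sigma)$. Hence $\operatorname{Var}\widehat W$ and $\operatorname{Cov}(\widehat W,\widetilde W)$ both equal $(1+o(1))\sigma^2$. Define
$$\chi_S=\frac{\widehat W-\mathbb E\widehat W}{\operatorname{Cov}(\widehat W,\widetilde W)}.$$
Property 1 follows from these estimates.

By the Cameron–Martin formula, $q_S(X)=\mathbb E\chi_S(\xi+\zeta_X)$. This shift multiplies each $\mathcal E(B)$ by $e^{\langle\zeta_B,\zeta_X\rangle}\ge1$, so it can only increase $\chi_S$. Thus $q_S(X)\ge\mathbb E\chi_S=0$. Since $q_S\ge0$, the integral in property 2 is at least $\mathbb E[\chi_S\widetilde W]=1$. ∎

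### 4.2 The tilt and its entropy

In this section let $L=\log z$, and put
$$h=\frac1{zL^{12}},\qquad s_k=\frac Lz(1+h)^k,\qquad\delta_k=s_{k+1}-s_k=hs_k,\qquad\ell_k=\log\frac1{\delta_k}.$$
Run the flow on $[s_0,s_0+t]$. Let $n$ be the largest integer with $s_n\le t/3$, so that $nh=O(L)$. For $0\le k<n$ define
$$w_k=\frac{(1+\eta)\,z}{mJ\sqrt{L\log(z/s_k)}},\qquad\lambda_k(x)=\Big(w_k-\frac{|x|^2}{8s_k}\Big)_+.$$
All the estimates below are uniform in $k$.

We have $\ell_k=(1+o(1))\log(z/s_k)\asymp L$ and $hw_k\asymp L^{-13}$. The quantity $\log(z/s_k)$ decreases from $(2-o(1))L$ to $(1+o(1))L$ in steps of size $\log(1+h)$. Since $\int_L^{2L}x^{-1/2}dx=J\sqrt L$, it follows that
$$h\sum_{k<n}w_k=(1+\eta+o(1))\frac zm,\qquad\ell_kw_k^2=\frac{((1+\eta)^2+o(1))\,z^2}{m^2J^2L}.\tag{4.2}$$

For the time slab $[s_k,s_{k+1}]$, tile the plane by a grid of squares $S$ of side $\ell_k^2\sqrt{\delta_k}$. Attach to each square the corresponding space-time translate $\chi_S$ of the variable in Lemma 7. Put
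$$\alpha_S=(1+\eta)\,h\sup_S\lambda_k.$$
Only finitely many $\alpha_S$ are nonzero, and $\alpha_S|\chi_S|\le CL^{-2}$.

Let $f_k$ be the average of $\prod_S(1-\alpha_S\chi_S)$ over a uniformly distributed translation of the grid, and let $f=\prod_{k<n}f_k$. For a fixed grid the factors are independent, positive and of mean one. The $f_k$ are independent too. So $f$ is a probability density.

Write $\operatorname{Ent}f=\mathbb E[f\log f]$. Entropy is convex, and it is additive over independent factors. Using $(1+x)\log(1+x)=x+(\frac12+o(1))x^2$ as $x\to0$, together with Lemma 7, we get
$$\operatorname{Ent}f_k\le\big((1+\eta)^2+o(1)\big)\frac{h^2\ell_k}{8\pi\delta_k}\ \sup_{\text{grids}}\sum_S|S|\sup_S\lambda_k^2.$$
The mesh of the grid is $o(\sqrt{s_kw_k})$. The last sum is therefore
$$(1+o(1))\int\lambda_k^2\,dx=(1+o(1))\frac{8\pi}3s_kw_k^3.$$
Thus $\operatorname{Ent}f_k\le\frac13((1+\eta)^2+o(1))\,h\ell_kw_k^3$. Summing with (4.2),
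$$\operatorname{Ent}f\le\big((1+\eta)^5+o(1)\big)\frac{\kappa z^3}{m^3L}.\tag{4.3}$$

### 4.3 The mean under the tilt

For a path $X$ on $[s_k,s_{k+1}]$ let $\pi_k(X)=\mathbb E[f_k\,\mathcal E(X)]$. Let $F_k(x)=\exp(|x|^2/(4s_k))$.

**Lemma 8.** Let $B$ be a Brownian motion from the origin, run for time $\delta_k$ and placed in the $k$th slab. For every $x\in\mathbb R^2$,
$$E\big[\pi_k(x+B)\,F_{k+1}(x+B_{\delta_k})\big]\le e^{2h-hw_k}F_k(x).$$

*Proof.* For a fixed grid, the Cameron–Martin formula and independence give
$$\mathbb E\Big[\mathcal E(X)\prod_S(1-\alpha_S\chi_S)\Big]=\prod_S\big(1-\alpha_Sq_S(X)\big).$$
By Lemma 7, every factor on the right lies in $[0,1]$. Keep only the factor of the square that contains the starting point $x$. For this square, $\alpha_S\ge(1+\eta)h\lambda_k(x)$.

Under the random translation of the grid, the position of $x$ in its square is uniform. Therefore
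$$\pi_k(x+B)\le1-(1+\eta)\,h\lambda_k(x)\,Q(B),\tag{4.4}$$
where, for a reference square $S$,
$$Q(B)=\frac1{|S|}\int_Sq_S(y+B)\,1\{y+B[0,\delta_k]\subset S\}\,dy.$$
Lemma 7 gives $Q\ge0$ and $EQ\ge1$. Also, $Q(B)=0$ unless $|B_{\delta_k}|\le\sqrt2\,\ell_k^2\sqrt{\delta_k}$.

A Gaussian integration gives
$$\frac{EF_{k+1}(x+B_{\delta_k})}{F_k(x)}=\frac{2+2h}{2+h}\exp\Big(-\frac h{1+h/2}\cdot\frac{|x|^2}{8s_k}\Big)\le e^{2h-hw_k+h\lambda_k(x)}=:r.$$
For the inequality we used $|x|^2/(8s_k)\ge w_k-\lambda_k(x)$ and $hw_k\le1$. Note that $r\le e^{2h}$. If $\lambda_k(x)=0$, the lemma now follows from $\pi_k\le1$.

Otherwise $|x|^2\le8s_kw_k$. On the event $Q(B)>0$ we then have
$$\log\frac{F_{k+1}(x+B_{\delta_k})}{F_k(x)}\ge-\frac{h|x|^2}{4s_k}-\frac{|x|\,|B_{\delta_k}|}{2s_k}\ge-2hw_k-2\ell_k^2\sqrt{hw_k}=-o(1).$$
By (4.4), the expectation in the lemma, divided by $F_k(x)$, is at most
$$r-(1+\eta-o(1))\,h\lambda_k(x)\le r\big(1-h\lambda_k(x)\big)\le e^{2h-hw_k}.\qquad∎$$

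Now let $B$ start from $x$ at time $s_0$. Iterate Lemma 8 using the Markov property, and note that $F_n\ge1$. On any fixed compact set, $F_0\le e^{Cz/L}$. So by (4.2), uniformly for $x$ in such a set,
$$E_x\prod_{k<n}\pi_k\big(B|_{[s_k,s_{k+1}]}\big)\le F_0(x)\exp\Big(2nh-h\sum_{k<n}w_k\Big)\le e^{-(1+\eta-o(1))z/m}.\tag{4.5}$$

### 4.4 Conclusion

If $m=1$, put $\bar f=f$. If $m=2$, put $\bar f=ff^*$, where $f^*$ is $f$ evaluated on the noise reflected in time about the midpoint of $[s_0,s_0+t]$. The variables $f$ and $f^*$ depend on the first and last thirds of this interval, so they are independent. By (4.3), in both cases,
$$\operatorname{Ent}\bar f\le\big((1+\eta)^5+o(1)\big)\frac{\kappa z^3}{m^2L}.$$

In both cases we also have
$$\mathbb E\big[\bar f\,Z_t^\varepsilon(\varphi,\psi)\big]\le e^{-(1+\eta-o(1))z}.\tag{4.6}$$
For $m=1$, this follows from the independence of the time slabs, (4.5), and the boundedness of $\psi$. For $m=2$, first bound the heat kernel across the untilted middle interval by $3/(2\pi t)$. The remaining integral factorizes. Apply (4.5) at the initial end with $x\in\operatorname{supp}\varphi$ and, by reversibility of Brownian motion, at the final end with $x\in\operatorname{supp}\psi$.

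Let $\mathcal A=\{Z_t^\varepsilon(\varphi,\psi)\le e^{-z}\}$ and $d\bar{\mathbb P}=\bar f\,d\mathbb P$. By (4.6) and Markov's inequality, $\bar{\mathbb P}(\mathcal A)=1-o(1)$. The standard entropy inequality
$$\bar{\mathbb P}(\mathcal A)\log\frac1{\mathbb P(\mathcal A)}\le\operatorname{Ent}\bar f+\log2$$
then gives
$$\mathbb P(\mathcal A)\ge\exp\Big(-\big((1+\eta)^5+o(1)\big)\frac{\kappa z^3}{m^2\log z}\Big).$$
This event is closed, so by (A) the bound also holds for $Z_t(\varphi,\psi)$. Let $z\to\infty$ and then $\eta\to0$. Together with Section 3, this proves Theorem 1. ∎

## 5. Negative moments and valleys

### Proof of Corollary 2

Write $Z=Z_t(\varphi,\psi)$. Then
$$\mathbb EZ^{-q}=\int_{\mathbb R}qe^{qz}\,\mathbb P(Z\le e^{-z})\,dz.$$
Put $z=x\sqrt{q\log q}$. By Theorem 1, locally uniformly in $x\in(0,\infty)$, the logarithm of the integrand is
$$q^{3/2}\sqrt{\log q}\,\big(x-2\kappa m^{-2}x^3+o(1)\big).$$
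The range $x\le x_0$ contributes at most $\exp(x_0q^{3/2}\sqrt{\log q})$, which is negligible for small $x_0$. For $x\ge x_1$ with $x_1$ large, Theorem 1 gives $\mathbb P(Z\le e^{-z})\le e^{-2qz}$, so that range is negligible too.

The maximum of $x-2\kappa m^{-2}x^3$ on $(0,\infty)$ is attained at $x=mJ/\sqrt2$ and equals $\frac23(2-\sqrt2)m$. Laplace's method completes the proof. ∎

### Proof of Theorem 3

Put $\alpha=3\kappa\gamma^3$. The claimed dimension is $2-\alpha$, and $\alpha=2$ exactly when $\gamma=\gamma_*$. If $z=\gamma g(e^{n+O(1)})+O(1)$, then
$$\frac{\kappa z^3}{\log z}=(\alpha+o(1))\,n\qquad(n\to\infty).\tag{5.1}$$

*Upper bound.* There are $r>0$ and a bump $\varphi_0$ such that $\varphi(\cdot-x)\ge\varphi_0$ for all $|x|\le r$. Cover a unit square $Q$ by finitely many discs of radius $r$. Translation invariance and Theorem 1 give
$$\mathbb P\Big(\inf_QH\le-z\Big)\le\exp\Big(-(\kappa-o(1))\frac{z^3}{\log z}\Big).$$
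In particular, the continuous function $e^H$ is almost surely positive everywhere.

By (5.1), the expected number of unit lattice squares that meet $\mathcal V_\gamma\cap\mathcal S_n$ is at most $e^{(2-\alpha+o(1))n}$. If $\alpha\le2$, then $\mathbb E\sum_n\nu_\rho^n(\mathcal V_\gamma)<\infty$ for every $\rho>2-\alpha$. Hence $\operatorname{Dim}_H\mathcal V_\gamma\le2-\alpha$ almost surely. If $\alpha>2$, the Borel–Cantelli lemma shows that $\mathcal V_\gamma$ is almost surely bounded.

*Lower bound.* Let $\alpha<2$ and fix $\sigma\in(\alpha/2,1)$. Let $Q\subset\mathcal S_n$ be a square of side $e^{\sigma n}$. It contains $M=e^{(2\sigma-o(1))n}$ points $x_i$ at mutual distances at least $3n$. Put $z_n=\gamma g(2e^n)$ and $Z_i^\varepsilon=Z_t^\varepsilon(\varphi(\cdot-x_i),1)$.

Let $\widetilde Z_i^\varepsilon\le Z_i^\varepsilon$ be the contribution of the paths that stay within distance $n$ of $x_i$. For large $n$ and small $\varepsilon$ these variables are independent, and $\mathbb E(Z_i^\varepsilon-\widetilde Z_i^\varepsilon)\le Ce^{-cn^2}$.

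If every $Z_i^\varepsilon$ exceeds $e^{-z_n}$, then either every $\widetilde Z_i^\varepsilon$ exceeds $\frac12e^{-z_n}$, or some difference $Z_i^\varepsilon-\widetilde Z_i^\varepsilon$ does. Therefore
$$\mathbb P\big(Z_i^\varepsilon>e^{-z_n}\text{ for all }i\big)\le\Big(1-\mathbb P\big(Z_1^\varepsilon<\tfrac12e^{-z_n}\big)\Big)^M+CMe^{z_n-cn^2}.$$
Both events in this display are open, so by (A) the inequality passes to the limit $\varepsilon\to0$. Theorem 1 and (5.1) now give
$$\mathbb P(\mathcal V_\gamma\cap Q=\varnothing)\le\exp\big(-e^{(2\sigma-\alpha-o(1))n}\big)+Ce^{-cn^2/2}.$$

This bound is summable over $n$ and over the squares of the grid $e^{\sigma n}\mathbb Z^2$ contained in $\mathcal S_n$. So almost surely, for all large $n$, the set $\mathcal V_\gamma$ meets every such square. In the language of [KKX], it is $\sigma$-thick.

We finish as in [KKX, Proposition 4.4]. Put $\rho=2(1-\sigma)$, and choose one point of $\mathcal V_\gamma$ in each of these squares. The number of chosen points in $\mathcal S_n$ is of order $e^{\rho n}$. A square of side $r\in[1,e^n]$ contains at most
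$$(2+re^{-\sigma n})^2\le9r^\rho$$
of them, and a larger square trivially contains at most $Cr^\rho$. Hence $\nu_\rho^n(\mathcal V_\gamma)\ge c$ for all large $n$, and $\operatorname{Dim}_H\mathcal V_\gamma\ge2(1-\sigma)$. Letting $\sigma\downarrow\alpha/2$ gives the dimension formula.

*The minimum.* For $\gamma>\gamma_*$ the set $\mathcal V_\gamma$ is bounded, and $H$ is locally bounded. Thus
$$\liminf_{R\to\infty}\ \frac{\min_{|x|\le R}H(x)}{g(R)}\ge-\gamma.$$
For $\gamma<\gamma_*$ the set $\mathcal V_\gamma$ meets $\mathcal S_n$ for every large $n$. Since $g(e^{n+O(1)})\sim g(e^n)$, the corresponding $\limsup$ is at most $-\gamma$. Let $\gamma\to\gamma_*$ along a sequence from each side. ∎
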